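\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notations}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\cM{\mathcal M}
\def\Per{\mathrm{Per}}
\def\Rat{\mathrm{Rat}}
\def\Fix{\mathrm{Fix}}
\def\diam{\operatorname{diam}}
\def\Tb{T_{\mathrm{bif}}}
\def\FS{\omega_{\mathrm{FS}}}
\def\un{{\underline n}}
\def\uw{{\underline w}}
\def\ur{{\underline\rho}}
\def\gen{\mathsf g}

\title[Cycles with prescribed multipliers]{Cycles of rational maps with prescribed multipliers: optimal speed and equidistribution without averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

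\begin{document}

\begin{abstract}
In an algebraic family of rational maps of degree $d$, consider the parameters having $p$ cycles of given periods and multipliers. Gauthier, Okuyama and Vigny proved that they equidistribute towards the bifurcation current $\Tb^p$ when the multipliers are averaged over circles of radius at most $1$, with an error of order $n^2d^{-n}$ in the period $n$. We obtain the error $nd^{-n}$, prove that it is optimal, and extend it to circles of any radius. We then remove the averaging: equidistribution holds for all multipliers for which the intersection is proper, be they attracting, neutral or repelling, in every algebraic family and every codimension. For hypersurfaces of the moduli space, this convergence is exponentially fast.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a holomorphic family $(f_\lambda)_{\lambda\in\Lambda}$ of rational maps of degree $d\ge2$, the Lyapunov exponent $L(\lambda)$ of the measure of maximal entropy is continuous and plurisubharmonic. DeMarco \cite{DeM} showed that $\Tb:=dd^cL$ is supported exactly on the bifurcation locus, and Bassanelli and Berteloot \cite{BB1} introduced its powers $\Tb^p$. Let $\Per_n(w)$ be the hypersurface of parameters having a cycle of period $n$ and multiplier $w$. A basic problem is to show that these hypersurfaces and their intersections equidistribute towards $\Tb$ and $\Tb^p$, and to find the speed.

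For $p=1$, the convergence $d^{-n}[\Per_n(w)]\to\Tb$ holds in every family when $|w|<1$ \cite{BB2,BB3}. For general $w$ it holds outside a polar set, and it is expected to hold without exception \cite{Du}. This has been proved in spaces of polynomials, by Bassanelli and Berteloot for $|w|=1$ \cite{BB3}, and by Buff and Gauthier \cite{BG} and Gauthier \cite{Ga} for all $w$. Okuyama \cite{O3} recently treated multipliers growing with $n$ in the full and the unicritical polynomial families.

For $p\ge2$, the reference result is that of Gauthier, Okuyama and Vigny \cite{GOV}. They average each multiplier over a circle of radius $\rho_j\le1$ and get the error
\begin{equation}\label{eq:old}
O\Bigl(\max_j\,(1+|\log\rho_j|)\,\sigma_2(n_j)\,d^{-n_j}\Bigr),\qquad \sigma_2(n):=\sum_{k\mid n}k^2\ge n^2 .
\end{equation}
Without averaging, they obtain convergence along sequences of periods with $\sum_k\max_jn_{j,k}^{-1}<\infty$, for multipliers outside a pluripolar set which depends on the sequence. They also treat attracting multipliers in top degree on the moduli space $\cM_d$; see \cite{FG} for polynomials.

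\begin{notation}
Throughout, $\Lambda$ is an irreducible quasi-projective variety of dimension $m$, which is either a subvariety of $\cM_d$ or the base of an algebraic family, and $1\le p\le m$. With $\mu$ the M\"obius function, put $d_n:=\sum_{k\mid n}\mu(n/k)(d^k+1)$. For $\un=(n_1,\dots,n_p)$, put $d_{|\un|}:=\prod_jd_{n_j}$. We call $\uw\in\C^p$ \emph{proper} if $\bigcap_j\Per_{n_j}(w_j)$ is empty or of pure codimension $p$. We then set
\[
S_\un(\uw):=\frac1{d_{|\un|}}\bigwedge_{j=1}^p[\Per_{n_j}(w_j)].
\]
For $\ur\in\,]0,\infty[^p$, the current $T^p_\un(\ur)$ is the average of $S_\un(\uw)$ over the torus $\{|w_j|=\rho_j\}$. A form $\Psi$ is DSH if $dd^c\Psi=U^+-U^-$ with $U^\pm$ positive, closed and of finite mass. The infimum of $\|U^+\|+\|U^-\|$ is denoted by $\|\Psi\|^*_{\rm DSH}$.
\end{notation}

\subsection*{Statement of the main results}

Our first result gives the optimal form of \eqref{eq:old} and lifts the restriction on the radii.

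\begin{Theorem}\label{thA}
For every compact $K\subset\Lambda$ there is $C(K)>0$ such that, for all $\un$, all $\ur\in\,]0,\infty[^p$ and every continuous DSH form $\Psi$ of bidegree $(m-p,m-p)$ supported in $K$,
\[
\bigl|\langle T^p_\un(\ur)-\Tb^p,\Psi\rangle\bigr|\le C(K)\max_j\frac{(1+\rho_j^2)\,n_j+|\log\rho_j|}{d^{n_j}}\;\|\Psi\|^*_{\rm DSH}.
\]
For radii at most $1$ this is optimal, both in the period and in the radius, already in the family $z^d+\lambda$.
\end{Theorem}

The error term in the count of hyperbolic components in \cite{GOV} improves accordingly (see \S\ref{sec:mass}).

The second result removes the averaging, with no exceptional set and no condition on the relative sizes of the periods.

\begin{Theorem}\label{thB}
Let $\gamma<1/2$. For every continuous form $\Psi$ of bidegree $(m-p,m-p)$ with compact support in $\Lambda$,
\[
\langle S_\un(\uw)-\Tb^p,\Psi\rangle\longrightarrow0\qquad\text{as }\min_jn_j\to\infty,
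\]
uniformly over the proper $\uw$ with $|w_j|\le d^{\gamma n_j}$ for all $j$.
\end{Theorem}

Properness is needed only to define $S_\un(\uw)$. The case $p=1$ proves, for algebraic families, the convergence expected in \cite{Du}. The statement is false for $\gamma>1/2$ (see \S\ref{sec:B}).

For hypersurfaces we also get a speed. Let $p_n(\lambda,w)$ be the multiplier polynomial, which defines $\Per_n(w)$.

\begin{Theorem}\label{thC}
Let $R>0$. Assume that $\Lambda$ contains a hyperbolic map (for instance $\Lambda=\cM_d$), or that $R<1$. For every compact $K\subset\Lambda$ there are $C,\theta>0$ such that, for all large $n$ and all $|w|\le R$,
\[
\bigl\|d_n^{-1}\log|p_n(\cdot,w)|-L\bigr\|_{L^1(K)}\le Ce^{-\theta n}.
\]
Hence $d_n^{-1}[\Per_n(w)]\to\Tb$ exponentially fast on $\mathcal C^2$ test forms.
\end{Theorem}

In the remaining cases of Theorem \ref{thB} we prove an exponential estimate on one side only (Proposition \ref{prop:lower}). We do not know whether a two-sided one always holds.

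Radii larger than $1$ require a bound for the number of weakly repelling cycles. The following one is valid for every rational map. We write $f^\#$ for the spherical derivative.

\begin{Theorem}\label{thD}
There is $A>0$, depending only on $d$, such that for every $f\in\Rat_d$ and every $n\ge1$,
\[
\sum_{z\in\Fix(f^n),\ |(f^n)'(z)|\ge1}|(f^n)'(z)|^{-2}\le A\,n^2\log\sup f^\#,
\]
where fixed points are counted with multiplicity.
\end{Theorem}

Such bounds are related to Hypothesis H of Przytycki, Rivera-Letelier and Smirnov \cite{PRS}, which Przytycki verified for unicritical polynomials \cite{Pr}.

For Theorem \ref{thA} we follow the scheme of \cite{GOV}, which rests on Okuyama's formulas \cite{O1}. The gain comes from Theorem \ref{thD} and from a version of a lemma of Denker, Przytycki and Urba\'nski \cite{DPU}; Okuyama \cite{O2} uses their lemma for iterated preimages.

For Theorem \ref{thB} we construct almost all the solutions and then compare total masses, as Briend and Duval \cite{BD1} do for periodic points. We show that, for most superattracting cycles, the multiplier sweeps out a huge disk while the parameter hardly moves. This is a quantitative counterpart of the universality of the Mandelbrot set \cite{Mc}. The estimates use DSH test functions, in the manner of Dinh and Sibony \cite{DS}, and a Riemann--Hurwitz count familiar from laminar currents \cite{Du2}.

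\section{Preliminaries}

\subsection{The Green function}
Let $[\cdot,\cdot]$ be the chordal metric of diameter $1$, let $D(x,r)$ be the closed chordal disk, and let $\FS$ be the Fubini--Study form of mass $1$. Sums over $c$ run over the $2d-2$ critical points, with multiplicity.

For $f\in\Rat_d$, let $g_f$ be the dynamical Green function normalized as in \cite[\S2.3]{GOV}. Put $\Phi_f(x,y):=\log[x,y]-g_f(x)-g_f(y)$. We use the following identities (see \cite{O1} and \cite[\S3.1]{GOV}):
\begin{gather}
\log f^\#=L(f)+\sum_c\Phi_f(\cdot,c)+2(g_f\circ f-g_f),\label{eq:factor}\\
\Phi_f(f(x),a)=\sum_{y\in f^{-1}(a)}\Phi_f(x,y),\qquad
\Phi_f(f^n(a),a)=\sum_{z\in\Fix(f^n)}\Phi_f(a,z).\label{eq:pull}
\end{gather}
Set $H(f):=1+\log\sup f^\#+\sup|g_f|$. This function is continuous, and $0<L(f)\le H(f)$. Thus, with a constant depending only on $d$,
\begin{equation}\label{eq:der}
\log f^\#=\sum_c\log[\cdot,c]+O(H(f)).
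\end{equation}
The resultant estimates of \cite[\S6.3]{GOV} give $H(f_\lambda)=O(\log(2+\|\lambda\|))$ for an algebraic family over a closed subvariety of $\C^N$.

\subsection{The multiplier polynomials}\label{sec:mult}
We refer to \cite[\S2.4 and \S4.1]{GOV}. Up to a root of unity, $p_n(f,w)=\prod_{\mathcal C}(w_{\mathcal C}-w)$. Here $\mathcal C$ runs over the $d_n/n$ cycles of formal period $n$, and $w_{\mathcal C}$ is the multiplier. The function $p_n(\cdot,w)$ is regular on $\Lambda$, of degree $O(d^n)$ uniformly in $w$. Put
\[
L_n^\rho(f):=\frac1{d_n}\sum_{\mathcal C}\log\max\{|w_{\mathcal C}|,\rho\}.
\]
Then $T^p_\un(\ur)=\bigwedge_jdd^cL_{n_j}^{\rho_j}$. By the degree bound, if $S$ is a product of currents among $\Tb$ and the $dd^cL_n^\rho$, and $U$ is positive and closed of complementary bidegree, then
\begin{equation}\label{eq:mass}
\int_\Lambda S\wedge U\le C\|U\|,
\end{equation}
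where $C$ is independent of the periods and the radii.

Generic $\uw$ are proper. As for any family of proper intersections, $S_\un(\uw)$ depends continuously on the proper value $\uw$.

\subsection{Orbits near the critical points}
Let $Q\ge A_0H(f)$, where $A_0=A_0(d)$ is so large that $Q\ge20$ and, by \eqref{eq:der}, $f^\#\le e^{Q/2}[\cdot,c]$ for every critical point $c$.

A \emph{trap of order $q$ at $c$} is a disk $D=D(c,r)$, with $e^{-Qq}\le r\le1/4$, such that $f^q(D)\subset D(c,r/2)$ and $(f^q)^\#\le1/4$ on $D$. Then $f^q$ is $\frac12$-Lipschitz on $D$, and its fixed point is the only periodic point of $f$ in $D$. In particular, \emph{a cycle of exact period $n$ meets no trap of order less than $n$}.

The next lemma adapts \cite[Lemma 2.3]{DPU} to orbits which need not lie in the Julia set.

\begin{lemma}\label{lm:DPU}
Let $c$ be a critical point, $x_i=f^i(x_0)$ and $\kappa_i:=-\log[x_i,c]$.
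\begin{enumerate}
\item If $q\ge1$ and $\kappa_0,\kappa_q\ge Qq$, then $D(c,4e^{-Qq})$ is a trap of order $q$.
\item If none of $x_0,\dots,x_q$ lies in a trap at $c$ of order at most $q$, then the sum of $\kappa_0,\dots,\kappa_q$, with one largest term omitted, is at most $Qq$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On this disk, $(f^q)^\#\le4e^{-Qq/2}\le1/100$, which suffices.

(2) We argue by induction on $q$, the case $q=0$ being empty. If one of the two largest terms has an index $0<i<q$, add the inequalities for the segments $[0,i]$ and $[i,q]$.

So assume that $\kappa_0,\kappa_q$ are the two largest, and let $t$ be their minimum. By (1), $t\le Qq$. Put $s_i:=t+\kappa_1+\dots+\kappa_{i-1}$. We want $s_q\le Qq$. If $s_i\le Qi$ for some $0<i<q$, add the inequality for $[i,q]$.

It remains to exclude that $s_i>Qi$ for all $1\le i\le q$. In that case put $D:=D(c,4e^{-t})$. We claim that
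\[
(f^i)^\#\le(4e^{Q/2})^ie^{-s_i}\le1/100\quad\text{on }D,\qquad1\le i\le q.
\]
This is clear for $i=1$. If it holds for some $i<q$, then $f^i(D)\subset D(x_i,e^{-t})\subset D(c,2e^{-\kappa_i})$, which gives it for $i+1$. The case $i=q$ shows that $D$ is a trap of order $q$ containing $x_0$, a contradiction.
\end{proof}

Put $d_*:=d^{2d-2}$. The following consequence is analogous to \cite[Lemma 3.4]{DPU}.

\begin{lemma}\label{lm:flat}
Let $f$ vary in a compact subset of $\Rat_d$, with $Q$ fixed. There is $Q'$ with the following property. If none of $x_0,\dots,x_{l-1}$ lies in a trap of order less than $l$, then every connected set $S\ni x_0$ satisfies
\[
\diam f^l(S)\ge(e^{-Q'l}\diam S)^{d_*}.
\]
\end{lemma}

\begin{proof}
Put $\delta_i:=\diam f^i(S)$ and $\beta_i:=\prod_c[x_i,c]$, so that $\beta_i\asymp f^\#(x_i)$. Below, $a$ denotes small positive constants.

The connected set $f^i(S)$ contains a point at distance at least $\delta_i/(5d)$ from the $d$ preimages of $x_{i+1}$. So \eqref{eq:pull} gives $\delta_{i+1}\ge a\delta_i^d$. The same set contains a point at distance exactly $a\beta_i\delta_i$ from $x_i$. So Taylor's formula gives $\delta_{i+1}\ge a\beta_i^2\delta_i$.

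For each $c$, mark one time at which $[x_i,c]$ is smallest. Use the first inequality at the marked times, of which there are at most $2d-2$, and the second at all other times. By Lemma \ref{lm:DPU}, the product of the $\beta_i$ over unmarked times is at least $e^{-(2d-2)Ql}$. The lemma follows.
\end{proof}

\section{Optimal approximation of the Lyapunov exponent}

In this section, implied constants depend only on $d$, unless otherwise stated.

\begin{theorem}\label{tm:approx}
For all $f\in\Rat_d$, $n\ge1$ and $\rho>0$,
\[
L_n^\rho(f)-L(f)=O\Bigl(\frac{(1+\rho^2)\,nH(f)+|\log\rho|}{d^n}\Bigr).
\]
\end{theorem}

\subsection{The radius one}\label{sec:one}
We prove the case $\rho=1$. By continuity, we may assume that $f$ has no parabolic or superattracting cycle. Take $Q=A_0H(f)$.

Sum \eqref{eq:factor} over $\Fix(f^k)$, use \eqref{eq:pull}, and apply M\"obius inversion. This gives
\[
\sum_{\mathcal C}\log|w_{\mathcal C}|=d_nL(f)+\sum_c\Sigma_c+O(Qn),\qquad
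\Sigma_c:=\sum_{k\mid n}\mu(n/k)\log[f^k(c),c].
\]
By \eqref{eq:der} and Lemma \ref{lm:DPU}, each cycle of exact period $n$ satisfies
\[
\log|w_{\mathcal C}|=\sum_c\log[c,\mathcal C]+O(Qn),
\]
where $[c,\mathcal C]$ is the distance from $c$ to $\mathcal C$. There are at most $2d-2$ attracting cycles. So it suffices to prove that, for each $c$,
\begin{equation}\label{eq:sigma}
\Sigma_c=\sum_{\mathcal C\text{ attracting, of exact period }n}\log[c,\mathcal C]+O(Qn).
\end{equation}

Put $\kappa_k:=-\log[f^k(c),c]$, so that $\kappa_0=\infty$. By Lemma \ref{lm:DPU}(1), a term on the right of \eqref{eq:sigma} is $O(Qn)$, unless $\mathcal C$ meets a trap of order $n$ at $c$ and hence attracts $c$. If there is no trap at $c$ of order at most $n$, then $\kappa_1+\dots+\kappa_n\le Qn$, and \eqref{eq:sigma} follows.

Otherwise let $D=D(c,r)$ be a trap of least order $q\le n$. Let $z\in D$ be its periodic point, and let $q'\mid q$ be the exact period of $z$. Lemma \ref{lm:DPU}(2) gives $\sum_{0<k<q}\kappa_k\le Qq$. We claim that for $k\ge q$,
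\begin{equation}\label{eq:kappa}
\kappa_k=O(Qq)\ \text{ if }q'\nmid k,\qquad \kappa_k=-\log[z,c]+O(Qq)\ \text{ if }q'\mid k.
\end{equation}

If $q'\nmid k$, the orbit of $f^k(c)$ under $f^q$ tends to $f^k(z)\ne z$. So $f^k(c)\notin D$ and $\kappa_k\le Qq$.

Let $q'\mid k$. All iterates of $f$ are $e^{Qq}$-Lipschitz on $D$, so $[f^k(c),c]\le(1+e^{Qq})[z,c]$. Conversely, either $[f^k(c),c]\ge r\ge[z,c]$, or $f^k(c)\in D$ and
\[
\tfrac12[z,c]\le[f^{qk}(c),c]\le\sum_{i<q}[f^{ik}(f^k(c)),f^{ik}(c)]\le qe^{Qq}[f^k(c),c].
\]
This proves \eqref{eq:kappa}.

The integer $n$ has at most $n/q$ divisors $k\ge q$. Therefore
\[
\Sigma_c=\log[z,c]\sum_{q'\mid k\mid n,\ k\ge q}\mu(n/k)+O(Qn).
\]
If $q'<q$, the minimality of $q$ and Lemma \ref{lm:DPU}(1) give $[z,c]>e^{-Qq'}$, so the first term is $O(Qn)$. If $q'=q$, the M\"obius sum is $0$ for $q<n$ and $1$ for $q=n$. In the last case, $[z,c]$ is the distance from $c$ to the cycle of $z$. In the other cases, no cycle of exact period $n$ attracts $c$. This proves \eqref{eq:sigma}.\qed

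\subsection{The proof of Theorem \ref{thD}}
The iterate $f^n$ has at most $(2d-2)n$ critical values. So Theorem \ref{thD} follows from the next statement, in which all constants are absolute.

\begin{proposition}
Let $h$ be a rational map of degree at least $2$ with $N$ critical values, and put $\Gamma:=\sup h^\#$. Then
\[
\sum_{z\in\Fix(h),\ |h'(z)|\ge1}|h'(z)|^{-2}=O(N\log\Gamma).
\]
\end{proposition}

\begin{proof}
Let $V$ consist of the critical values together with $h(0),h(1),h(\infty)$. Define $\varrho>0$ by
\[
\varrho(y)^{-2}:=\sum_{v\in V}\bigl([y,v]^2+\Gamma^{-4}\bigr)^{-1}.
\]
Then $\varrho(y)\le\sqrt2\max\{[y,V],\Gamma^{-2}\}$ and $\int\varrho^{-2}\FS=O(N\log\Gamma)$. Termwise differentiation gives $|\nabla\log\varrho|=O(\varrho^{-1})$ and $|\nabla^2\log\varrho|=O(\varrho^{-2})$. In particular $\varrho$ is $O(1)$-Lipschitz.

\emph{Step 1: the local scale.} Suppose $h^\#(z)\ge1/2$. Put $\varrho_z:=\varrho(h(z))$ and $s_z:=\varrho_z/h^\#(z)$. Use charts centered at $z$ and $h(z)$ given by rotations of the sphere. We claim that $\zeta\mapsto h(s_z\zeta)/\varrho_z$ is holomorphic and univalent on a disk of absolute radius around $0$.

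If $[h(z),V]\ge\Gamma^{-2}$, the local inverse of $h$ extends to the open disk of radius $[h(z),V]$ around $h(z)$, where it omits $0,1,\infty$. By Montel's theorem, it maps a proportionally smaller disk into $D(z,1/2)$. Koebe's theorem then gives the claim. Otherwise $s_z=O(\Gamma^{-2})$, and the claim follows from the Cauchy estimate $h''=O(\Gamma^2)$ on a disk of radius $\asymp\Gamma^{-1}$.

The rescaled map has derivative of modulus $1$ at $0$. So its derivatives up to order three are $O(1)$ on a smaller disk of absolute radius.

\emph{Step 2: a test function.} Fix a small $a>0$ and two smooth functions $\alpha,\beta\ge0$ as follows. We take $\alpha=1$ on $[0,a^2]$ and $\alpha=0$ on $[4a^2,\infty[$. We take $\beta=0$ on $[0,\frac12]$, $\beta=1$ on $[\frac23,\frac32]$, $\beta>0$ on $[1,\infty[$, and $\beta(t)=t^{-2}$ for $t\ge2$. Set
\[
\chi(z):=\alpha\bigl([z,h(z)]^2/\varrho_z^2\bigr)\,\beta(h^\#(z)),\qquad \phi(z):=\log\bigl([z,h(z)]/\varrho_z\bigr).
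\]
On the support of $\chi$ we have $\varrho(z)\asymp\varrho_z$. By Step 1, we also have there
\[
|\nabla^2\chi|=O\bigl((h^\#)^{-2}s_z^{-2}\bigr)=O(\varrho^{-2}).
\]
The Poincar\'e--Lelong formula gives
\[
\sum_{z\in\Fix(h)}\chi(z)=\int\phi\,dd^c\chi+\int\chi\,\bigl(\FS+h^*\FS+h^*dd^c\log\varrho\bigr).
\]
The left side dominates the sum to be estimated, up to a constant. The last integrand is $O(\chi s_z^{-2})\FS=O(\varrho^{-2})\FS$.

\emph{Step 3: the first integral.} Let $z$ be in the support of $dd^c\chi$. Then $[z,h(z)]\ge a\varrho_z$ or $h^\#(z)\notin\,]\frac23,\frac32[$. Now use the chart centered at $z$ for both source and target, and set
\[
u(\zeta):=\bigl(h(s_z\zeta)-s_z\zeta\bigr)/\varrho_z.
\]
This function is holomorphic and $O(1)$ on a disk of absolute radius. By the above alternative, $|u(0)|+|u'(0)|$ is bounded below. So $u$ ranges in a compact family of nonzero holomorphic functions. Since $\phi=\log|u|+O(1)$, we get $\int_{D_z}|\phi|\,\FS=O(s_z^2)$, where $D_z:=D(z,a's_z)$ and $a'>0$ is absolute. Also $\varrho\asymp\varrho_z$ on $D_z$.

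Cover the support of $dd^c\chi$ by such disks, with the concentric disks $\frac15D_z$ pairwise disjoint. Summing gives $\int|\phi|\,|dd^c\chi|=O(\int\varrho^{-2}\FS)$, which ends the proof.
\end{proof}

\subsection{Arbitrary radii}
For $\rho\le1$ we have $0\le d_n(L_n^1-L_n^\rho)\le(2d-2)|\log\rho|$. On the other hand, each cycle contributes $n$ terms to the sum in Theorem \ref{thD}, so
\begin{equation}\label{eq:square}
\sum_{\mathcal C}\min\{1,|w_{\mathcal C}|^{-2}\}=O(nH(f)).
\end{equation}
Since $\log^+t\le t^2$, this gives $0\le d_n(L_n^\rho-L_n^1)=O(\rho^2nH(f))$ for $\rho\ge1$. With \S\ref{sec:one}, this proves Theorem \ref{tm:approx}.\qed

\section{Equidistribution of the averaged currents}

\subsection{The proof of Theorem \ref{thA}}
As in \cite[\S4.1]{GOV}, write
\[
T^p_\un(\ur)-\Tb^p=\sum_jS_j\wedge dd^c(L^{\rho_j}_{n_j}-L),\qquad S_j:=\Tb^{j-1}\wedge\bigwedge_{i>j}dd^cL^{\rho_i}_{n_i}.
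\]
If $dd^c\Psi=U^+-U^-$, the $j$-th term, tested against $\Psi$, has modulus at most
\[
\sup_K|L^{\rho_j}_{n_j}-L|\int S_j\wedge(U^++U^-).
\]
Theorem \ref{tm:approx} and \eqref{eq:mass} give the estimate, with $C(K)=O(\sup_KH)$. On $\cM_d$, we replace $H$ by its infimum over the conjugacy class.

We now prove optimality. Let $f_\lambda(z)=z^d+\lambda$, $F_i(\lambda):=f_\lambda^i(0)$, $\rho\le1$ and $n\ge2$. Put $u_n:=d_n(L_n^\rho-L)$. Multiplying $f_\lambda'$ over the points of formal period $n$ gives
\begin{equation}\label{eq:uni}
\log|p_n(\lambda,0)|=d_n\log d+(d-1)\sum_{k\mid n}\mu(n/k)\log|F_k(\lambda)|.
\end{equation}
Hence $u_n$ is harmonic outside the connectedness locus and tends to $0$ at infinity.

Choose $\lambda_0$ with $\lambda_0^{d-1}=e^{2i\pi/d}-1$. Then $0$ is not periodic, and $F_2(\lambda_0)$ is a repelling fixed point. For $\lambda$ near $\lambda_0$, let $b(\lambda)$ be the multiplier of this fixed point and let $P_\lambda:\C\to\C$ be its Poincar\'e linearizing map. Write $F_2(\lambda)=P_\lambda(\xi(\lambda))$, where $\xi(\lambda_0)=0$ and $\xi\not\equiv0$. Since $0$ is not a postcritical point of $f_{\lambda_0}$, there is a holomorphic function $\xi_0$ near $\lambda_0$ with $P_\lambda(\xi_0(\lambda))=0$.

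By Rouch\'e's theorem, the equation $\xi=\xi_0b^{2-n}$ has solutions $\lambda_n\to\lambda_0$. At $\lambda_n$ we have $F_i=P_{\lambda_n}(\xi_0b^{i-n})$ for $2\le i\le n$. So $0$ has exact period $n$, and the points $F_1,\dots,F_{n-1}$ stay bounded away from $0$. All but $O(1)$ of them are close to the repelling fixed point.

As $\lambda\to\lambda_n$, the multiplier of this cycle is equivalent to $\prod_{i=1}^n(dF_i^{d-1})$. In $u_n$ it is replaced by $\rho$. As $L(\lambda_n)=\log d$, formula \eqref{eq:uni} gives
\[
u_n(\lambda_n)=\log\rho-\sum_{0<i<n}\log|dF_i(\lambda_n)^{d-1}|+O(\#\{k:k\mid n\})\le-|\log\rho|-an
\]
for some $a>0$ and all large $n$. Finally, take
\[
\Psi:=\log\max\{|\lambda-\lambda_n|,10\}-\log\max\{|\lambda-\lambda_n|,\delta\}.
\]
It is supported in a fixed disk, and $\|\Psi\|^*_{\rm DSH}\le2$. As $\delta\to0$, the pairing $\langle T_n^1(\rho)-\Tb,\Psi\rangle$ tends to $-u_n(\lambda_n)/d_n\ge(an+|\log\rho|)/d_n$.\qed

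\subsection{Total masses}\label{sec:mass}
For $\Lambda$ closed in $\C^N$, put $\varphi:=\frac12\sum_a\log(1+|x_a|^2)$ and $\omega:=dd^c\varphi=\sum_ax_a^*\FS$. We compute masses with $\omega$.

\begin{corollary}\label{cor:mass}
Suppose that $\Lambda$ is closed in $\C^N$ and carries an algebraic family. For fixed $\ur$,
\[
\|T^p_\un(\ur)\|=\|\Tb^p\|+O\bigl(\max_jn_jd^{-n_j}\bigr).
\]
\end{corollary}

\begin{proof}
We use the cutoff of \cite[\S6.3]{GOV}, namely
\[
\Psi_t:=t^{-1}\bigl(\max\{\varphi,2t\}-\max\{\varphi,t\}\bigr)\,\omega^{m-p}.
\]
Its DSH seminorm is $O(1/t)$, and $H=O(t)$ on its support. Apply Theorem \ref{thA} and let $t\to\infty$.
\end{proof}

This comparison of masses is the source of the error term in the count of hyperbolic components of disjoint type in \cite[\S6.3]{GOV}. So $\sigma_2(n_j)$ can be replaced by $n_j$ there.

\section{Cycles with a given multiplier along a curve}

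We call $\Lambda$ \emph{prepared} if the following holds. It is smooth and closed in $\C^N$, and $x_1,\dots,x_m$ are local coordinates at every point. It carries an algebraic family whose critical points are given by morphisms $c:\Lambda\to\PP^1$.

Assume this, and put $F_i=F_i^c:=f_\lambda^i(c(\lambda))$. By \cite{DeM,DF}, there are positive closed currents $T_c$ such that
\begin{equation}\label{eq:Tc}
\Tb=\sum_cT_c,\qquad F_i^*\FS=d^iT_c-dd^cG_i,\qquad G_i:=g_{f_\lambda}(F_i).
\end{equation}

A \emph{curve} is a smooth irreducible affine curve $Z$ with a finite morphism $\lambda:Z\to\Lambda$. We pull everything back to $Z$ without changing notation, and write $f_x$ for $f_{\lambda(x)}$. Let $\gen(Z)$ be the genus of the compactification $\bar Z$, and let $\deg Z:=\int_Z\omega\ge1$. For $u:\bar Z\to\PP^1$, the standard height estimate reads $\deg f(u)=d\deg u+O(\deg Z)$, uniformly in $Z$. Consequently,
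\begin{equation}\label{eq:height}
\deg F_i=O(d^i\deg Z),\qquad \deg u=O(\deg Z)\ \text{ if $u$ is periodic}.
\end{equation}

\begin{proposition}\label{prop:curve}
Let $K\subset\Lambda$ be compact and $0\le\gamma<1/2$. There are $C,\theta>0$ with the following property. Let $Z$ be a curve, and let $|w|\le d^{\gamma n}$ be such that $p_n(\cdot,w)\not\equiv0$ on $Z$. Then, for every $\mathcal C^2$ function $\psi\ge0$ on $\Lambda$ supported in $K$,
\[
\int_Z\psi\,\bigl(d_n^{-1}[\Per_n(w)]-\Tb\bigr)\ge-C\,(\deg Z+\gen(Z))\,e^{-\theta n}\|\psi\|_{\mathcal C^2}.
\]
\end{proposition}

\subsection{Choice of constants}
Fix a compact neighborhood $K'$ of $K$, and let $Z_K,Z_{K'}$ be the preimages of $K,K'$ in $Z$. Fix $Q,Q'$ valid on $K'$. Choose $M\ge d$ such that, over $K'$, the maps $c$ have $\mathcal C^2$ norm at most $M$ and the maps $(\lambda,z)\mapsto f^i_\lambda(z)$ have $\mathcal C^2$ norm at most $M^i$. Fix $\gamma<\gamma_1<\gamma_2<1/2$.

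We choose first $C_1$ large, then $\varepsilon>0$ small, and we assume $n$ large. None of these choices depends on $Z$. Set
\[
R:=2d^{\gamma n},\qquad k:=\lfloor\varepsilon n\rfloor,\qquad r:=M^{-2k},\qquad\eta:=M^{-C_1k}.
\]
Let $j$ be the least integer with $d^j\ge\eta^{-2}$, and put $t_i:=j+ik$. Let $I$ be such that $b:=n-t_I\in[k,2k[$, and put $l:=j+b$. Thus $n=Ik+l$ and $l=O(k)$, with a constant independent of $\varepsilon$.

Finally let $s:=\lfloor\varepsilon_1k\rfloor$, where $0<\varepsilon_1<1/2$ is so small that
\begin{equation}\label{eq:s}
M^{2s}\bigl(d^{-(1-2\gamma_2)k}+r^2+M^{2k}d^{-j}\bigr)=O(d^{-s}).
\end{equation}

Fix a critical point $c$. If $F_n\equiv c$ on $Z$, then $T_c=0$ on $Z$ by \eqref{eq:Tc}, and we ignore $c$. Otherwise put $E:=\{x\in Z:[F_n,c]\le\eta\}$ and
\[
\nu:=d^{-n}\bigl(F_n^*\FS+c^*\FS+dd^c\log\max\{[F_n,c],\eta\}\bigr).
\]
This is a positive measure supported on $E$. By Stokes' formula, on a compact component of $E$, the mass of $d^n\nu$ is the number of solutions of $F_n=c$. By \eqref{eq:Tc},
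\begin{equation}\label{eq:nu}
\int\psi\,d\nu=\int_Z\psi\,T_c+O(nd^{-n}\deg Z)\|\psi\|_{\mathcal C^2}.
\end{equation}

\subsection{Most parameters are good}
We call $x\in Z_K$ \emph{good} if:
\begin{itemize}
\item[(G1)] $(f_x^k)^\#(F_{t_i}(x))\ge d^{\gamma_2k}$ for $0\le i<I$;
\item[(G2)] $F_j$ has an inverse branch $\sigma$ on $D(F_j(x),r)$, sending the center to $x$, such that $\lambda\circ\sigma$ is $(\eta/r)$-Lipschitz.
\end{itemize}

\begin{lemma}\label{lm:good}
The points of $Z_K$ which are not good have $\nu$-measure $O((\deg Z+\gen(Z))d^{-s})$.
\end{lemma}

\begin{proof}
Let $t\le n-k$. By \eqref{eq:Tc},
\[
\nu=d^{-t-s}F_{t+s}^*\FS+d^{-n}c^*\FS+dd^cU,\qquad U=O(d^{-t-s})\text{ on }Z_{K'}.
\]
On $Z_{K'}$ we also have $F^*_{t+s}\FS=O(M^{2s})(F_t^*\FS+\omega)$.

For a smooth function $\chi\ge0$ on $Z$ with $\chi=O(1)$, put $\mathcal N(\chi):=\int_Z(|dd^c\chi|+d\chi\wedge d^c\chi)$. Multiply $\chi$ by a fixed cutoff on $\Lambda$, equal to $1$ on $K$ and supported in $K'$, and integrate by parts. The Cauchy--Schwarz inequality controls the cross terms, and we obtain
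\begin{equation}\label{eq:transfer}
\int_{Z_K}\chi\,d\nu\le CM^{2s}d^{-t}\Bigl(\int_{Z_{K'}}\chi\,F_t^*\FS+\deg Z\Bigr)+Cd^{-t-s}\mathcal N(\chi).
\end{equation}

\emph{Failure of} (G1). Let $t=t_i$ with $i<I$. After a rotation, neither $F_t$ nor $F_{t+k}$ is identically $0$ or $\infty$. Choose one of the two charts $z,1/z$ at the source and one at the target. Let $u_1,u_2,u_3$ be the expressions of $F_t$, $F_{t+k}$ and $(f^k)'(F_t)/(2d^{\gamma_2k})$ in these charts. By \eqref{eq:height} and the chain rule, they are rational functions of degree $O(d^{t+k}\deg Z)$. Where (G1) fails for this $i$, one of the four choices of charts gives $|u_1|,|u_2|,|u_3|\le1$.

Take $\chi:=\chi_0(u_1)\chi_0(u_2)\chi_0(u_3)$, where $\chi_0$ is a fixed cutoff, equal to $1$ on $\{|z|\le1\}$ and supported in $\{|z|\le2\}$. Then $\mathcal N(\chi)=O(d^{t+k}\deg Z)$. On the support of $\chi$ in $Z_{K'}$,
\[
F_{t+k}^*\FS\le C\bigl(d^{2\gamma_2k}F_t^*\FS+M^{2k}\omega\bigr).
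\]
So \eqref{eq:transfer} at time $t+k$, together with \eqref{eq:s}, gives $\int_{Z_K}\chi\,d\nu=O(d^{-s}\deg Z)$. There are $I=O(1/\varepsilon)$ values of $i$.

\emph{Failure of} (G2). If $F_j$ is constant, apply \eqref{eq:transfer} with $t=j$ and $\chi=1$. Otherwise, cover $\PP^1$ by disks $D_a$ of radius $r$ such that the open disks $8D_a$ have bounded overlap. Call a component of $F_j^{-1}(8D_a)$ in $\bar Z$ \emph{bad} if it has degree at least $2$, or if its $\omega$-area exceeds a small fixed multiple of $\eta^2$.

A holomorphic disk of area $\mathsf a$ in $(\PP^1)^N$ maps the concentric half-disk to a set of diameter $O(\sqrt{\mathsf a})$ \cite[Appendix]{BD2}. With Cauchy's estimate, this shows that (G2) holds at every point of $Z_K$ which lies over $D_a$ in a component that is not bad.

A component of degree $e\ge2$ contains at least $e-1\ge e/2$ critical points of $F_j$. By the Riemann--Hurwitz formula, the sum of the degrees of all bad components is therefore
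\[
O\bigl(\gen(Z)+\deg F_j+\eta^{-2}\deg Z\bigr)=O(\mathsf e),\qquad\mathsf e:=d^j(\deg Z+\gen(Z)).
\]
Let $\chi_a$ be a standard cutoff, equal to $1$ on $D_a$ and supported in $2D_a$. Let $\chi$ be the sum of the restrictions of the functions $\chi_a\circ F_j$ to the corresponding bad components. Then $\chi=O(1)$, $\mathcal N(\chi)=O(\mathsf e)$ and $\int\chi F_j^*\FS=O(r^2\mathsf e)$. We conclude by \eqref{eq:transfer} with $t=j$, and \eqref{eq:s}.
\end{proof}

\subsection{Confinement near a good parameter}
Let $x_0\in E$ be good. Put $y_i:=F_{t_i}(x_0)$ and $\Delta:=\sigma(D(y_0,r))$. The image of $\Delta$ in $\Lambda$ lies within $\eta$ of $\lambda(x_0)$.

\begin{lemma}\label{lm:conf}
Let $E_0$ be the component of $E$ containing $x_0$.
\begin{enumerate}
\item We have $E_0\subset\Delta$.
\item Let $x_1\in E_0$ satisfy $F_n(x_1)=c(x_1)$. Then $c(x_1)$ has exact period $n$. Moreover, along every path in
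\[
\{(x,z)\in Z\times\PP^1:\ f_x^n(z)=z,\ |(f_x^n)'(z)|<R\}
\]
starting at $(x_1,c(x_1))$, the point $x$ stays in $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\Delta$, the derivative of $f_x^k$ on $D(y_i,r)$ differs from that of $f_{x_0}^k$ at $y_i$ by $O(M^{-k})$. By (G1), $f_x^k$ is injective on $D(y_i,r)$ and has an inverse branch $D(y_{i+1},r)\to D(y_i,r/4)$. This branch is $d^{-\gamma_1k}$-Lipschitz, and it is $M^k$-Lipschitz in $\lambda$.

Let $h_x:D(y_I,r)\to D(y_0,r/4)$ be the composition of these $I$ branches, and put $\tau:=d^{-\gamma_1Ik}$. By (G2), for $x,x'\in\Delta$ and $u,u'\in D(y_I,r)$,
\begin{equation}\label{eq:chain}
(f_x^{Ik})^\#(h_x(u))\ge\tau^{-1},\qquad[h_x(u),h_{x'}(u')]\le\tau+\tfrac14[F_j(x),F_j(x')].
\end{equation}
We use the following continuation principle. Suppose that $x\in\Delta$ and $y\in\PP^1$ move continuously, with $f_x^{Ik}(y)\in D(y_I,r)$. If $y=h_x(f_x^{Ik}(y))$ initially, then this holds throughout. Indeed, by the injectivity above, the condition is both open and closed.

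\medskip
\emph{Proof of} (1). At $x_0$, none of $F_{t_I},\dots,F_n$ lies in a trap of order $q\le2k$. Otherwise some $F_{n+i}$, with $1\le i\le q$, would lie in the concentric disk of half the radius. Since $[F_{n+i},F_i]\le M^{2k}\eta\le\frac12e^{-2Qk}$, the point $F_i$ would lie in the trap. This would force $(f_{x_0}^{Ik})^\#(y_0)\le M^{4k}$, contrary to \eqref{eq:chain}.

Follow a path in $E$ from $x_0$, as long as $x\in\Delta$ and $F_{t_I}(x)\in D(y_I,r)$. By continuation, $F_j(x)=h_x(F_{t_I}(x))\in D(y_0,r/4)$. Let $S$ be the connected set traced by $F_{t_I}(x)$. Since $[F_n,c]\le\eta$ along the path, $\diam f_{x_0}^b(S)=O(M^{2k}\eta)$. For $C_1$ large, Lemma \ref{lm:flat} gives $\diam S\le r/4$.

So both conditions keep holding with room to spare, and the path never leaves $\Delta$. This proves (1). It also shows that $F_j\in D(y_0,r/4)$ and $F_{t_I}\in D(y_I,r/4)$ on $E_0$.

\medskip
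\emph{Proof of} (2). A proper divisor of $n$ has a multiple in $[j,t_I[$. By \eqref{eq:chain}, the orbit of $c(x_1)$ meets no critical point at these times. So its exact period is $n$.

Write $\zeta_a:=f_{x_1}^a(c(x_1))$ and, along the path, $z_a:=f_x^a(z)$, with indices modulo $n$. Put $B:=e^{C_2k}$. Here $C_2$ is independent of $\varepsilon$, and so large that $B$ exceeds $100/r$ and each of the finitely many quantities of the form $(\text{constant})^l$ used below. Since
\[
R\tau=2d^{\gamma n-\gamma_1(n-l)},
\]
we can choose $\varepsilon$ so that $R\tau$, and hence $\tau$, is smaller than any prescribed power of $B^{-1}$.

\emph{A gap.} Consider the pairs $(a,c')$, where $-b\le a<j$ and $c'$ is a marked critical point. Put $e(a,c'):=[\zeta_a,c'(x_1)]$. By Lemma \ref{lm:DPU}, for each $c'$, the product of the $e(a,c')$ with a smallest one omitted is at least $B^{-1}$. So at most $2d-2$ of these numbers are less than $B^{-1}$.

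Hence we can choose $\xi=B^{-(2d_*)^i}$, with $2\le i\le2d$, such that no $e(a,c')$ lies in $]\xi,\xi']$, where $\xi':=\xi^{1/(2d_*)}\le B^{-8}$. Call a pair \emph{close} if $e(a,c')\le\xi$. There are at most $2d-2$ close pairs.

Follow the path as long as
\begin{equation}\label{eq:boot}
x\in\sigma(D(\zeta_j,\xi))\qquad\text{and}\qquad z_{-b}\in D(y_I,r).
\end{equation}
We show that both conditions then hold with half the radii, which proves (2).

\emph{The cycle moves little.} The distance from $\lambda(x)$ to $\lambda(x_1)$ is at most $\xi$. By continuation $z_j=h_x(z_{-b})$, so \eqref{eq:chain} gives
\begin{equation}\label{eq:zj}
[z_j,\zeta_j]\le\tau+\xi/4\le\xi/3.
\end{equation}
The connected set $S$ traced by $z_{-b}$ thus satisfies $\diam f_{x_1}^l(S)\le B\xi$. Lemma \ref{lm:flat} gives $\diam S\le B^2\xi'^2\le r/4$. This improves the second condition in \eqref{eq:boot}. It also gives $[z_a,\zeta_a]\le B^3\xi'^2\le\xi'/4$ for $-b\le a<j$. Therefore $[z_a,c'(x)]\ge e(a,c')/2$ for every pair which is not close.

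\emph{The cycle passes very near a critical point.} The multiplier has modulus less than $R$, so $(f_x^l)^\#(z_{-b})\le R\tau$ by \eqref{eq:chain}. By \eqref{eq:der},
\[
\prod_{(a,c')}[z_a,c'(x)]\le BR\tau.
\]
The product over the pairs which are not close is at least $(B^{-2}\xi)^{2d-2}$. Since $R\tau$ is smaller than any prescribed power of $B^{-1}$, some close pair satisfies
\[
[z_a,c'(x)]\le\xi^2.
\]

\emph{The orbit of $c$ follows the cycle.} We now work at the parameter $x$, and use the inequality $[f_x(y),f_x(c'')]\le M[y,c'']^2$, valid at any critical point $c''$.

Suppose that $a\ge0$. As the pair is close at $x_1$, we have $[F_a,c']\le B\xi$ at $x$. So $F_{a+1}$ and $z_{a+1}$ are both within $MB^2\xi^2$ of $f_x(c')$.

Suppose that $a<0$. Closeness gives $[f_x^{|a|}(c'),c]\le B\xi$, and hence $[z_0,c]\le2B\xi$. So $[z_1,F_1]\le4MB^2\xi^2$.

In both cases, iterating up to time $j$ gives $[z_j,F_j(x)]\le B^4\xi^2\le\xi/6$. With \eqref{eq:zj}, we get $[F_j(x),\zeta_j]\le\xi/2$. This improves the first condition in \eqref{eq:boot}.
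\end{proof}

\subsection{The proof of Proposition \ref{prop:curve}}
We may assume $\|\psi\|_{\mathcal C^2}=1$ and $n$ large. Write $\mathcal E$ for any quantity which is $O((\deg Z+\gen(Z))e^{-\theta n})$ for some fixed $\theta>0$.

Let $P_c$ be the divisor of the solutions of $F_n^c=c$ which lie in components of $E$ containing a good point. By Lemma \ref{lm:conf}(1), these components are compact, with images of diameter at most $2\eta$ in $\Lambda$. On each of them, $d^n\nu$ and $P_c$ have the same mass. By \eqref{eq:nu} and Lemma \ref{lm:good},
\begin{equation}\label{eq:centers}
\int_Z\psi\,\Tb\le d^{-n}\sum_c\langle P_c,\psi\rangle+\mathcal E.
\end{equation}

Let $X\subset Z\times\PP^1$ be the divisor of points of formal period $n$. We replace its components by their normalizations and keep their multiplicities. Let $\pi:X\to Z$ be the projection and $W:X\to\C$ the multiplier. Then $\pi_*[W=w]=n[\Per_n(w)]$.

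Let $Y$ be the union of the relatively compact components of $\{|W|<R\}$ whose images in $\Lambda$ have diameter at most $2\eta$. It is invariant under the dynamics. On each of its components, $W$ is a proper map onto the disk of radius $R$. So it takes the values $0$ and $w$ equally often. As $[\Per_n(w)]$ has mass $O(d^n\deg Z)$ on $Z$, we get
\begin{equation}\label{eq:move}
\frac1n\bigl\langle[W=0]|_Y,\psi\circ\pi\bigr\rangle\le\int_Z\psi\,[\Per_n(w)]+O(\eta\,d^n\deg Z).
\end{equation}

By Lemma \ref{lm:conf}(2), for each point $x_1$ of $P_c$, the $n$ points of the cycle $\mathcal C$ of $c(x_1)$ belong to $Y$. Near $x_1$ this cycle moves holomorphically. Let $z$ be its point near $c$. Then $f^n(c)-c$ equals $c-z$ times a unit, since the multiplier is close to $0$. Factoring $f'$ along the cycle therefore gives
\[
\operatorname{ord}_{x_1}w_{\mathcal C}=\sum_{c:\ c(x_1)\in\mathcal C}\operatorname{ord}_{x_1}(F_n^c-c).
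\]
So $\sum_c\langle P_c,\psi\rangle$ is at most the left side of \eqref{eq:move}. We conclude with \eqref{eq:centers} and $d_n=d^n+O(d^{n/2})$.\qed

\section{Equidistribution without averaging}

\subsection{A lower bound in every codimension}
In this subsection $\Lambda$ is prepared. Fix linear forms $\ell_1,\dots,\ell_{m-p}$ on $\C^N$, and put $\Theta:=\bigwedge_a\ell_a^*\FS$.

\begin{proposition}\label{prop:lower}
Let $K\subset\Lambda$ be compact and $0\le\gamma<1/2$. There are $C,\theta>0$ such that, for all $\un$, all proper $\uw$ with $|w_j|\le d^{\gamma n_j}$, and every $\mathcal C^2$ function $\psi\ge0$ supported in $K$,
\[
\langle S_\un(\uw)-\Tb^p,\psi\,\Theta\rangle\ge-Ce^{-\theta\min_jn_j}\|\psi\|_{\mathcal C^2}.
\]
\end{proposition}

We will apply Proposition \ref{prop:curve} to curves cut out by multiplier conditions. Their degree is exponential in the periods, but the ratio of genus to degree is only polynomial.

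\begin{lemma}\label{lm:genus}
Let $q\le m$, $n_1,\dots,n_{q-1}\le n$ and $s\ge1$. Let each of $u_1,\dots,u_{m-q}$ be one of the $\ell_a$ or one of the $F_s^c$. For almost all $(w_i)$ and $(b_a)$, the cycle
\[
\bigwedge_{i<q}[\Per_{n_i}(w_i)]\wedge\bigwedge_a[u_a=b_a]
\]
is a positive combination of images of curves $Z$ with $\gen(Z)=O(n^3+sd^s)\deg Z$.
\end{lemma}

\begin{proof}
Let $X$ be the variety of tuples $(\lambda,z^1,\dots,z^{q-1})$, where $z^i$ has exact period $n_i$ and multiplier $W_i\ne1$. It is \'etale over $\Lambda$. By Sard's theorem, for almost all values, the equations $W_i=w_i$ and $u_a=b_a$ meet transversally in $X$. Their solution set is a smooth curve, possibly empty, which is finite over $\Lambda$. Its direct image is $n_1\cdots n_{q-1}$ times the cycle in the statement.

Let $Z$ be a component. Choose a linear form $\xi$ on $\C^N$ having a pole at each point of $\bar Z\setminus Z$. On $Z$, the form $d\xi$ has the same zeros, with the same orders, as the Jacobian
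\[
J:=\det\frac{\partial(W_1,\dots,W_{q-1},u_1,\dots,u_{m-q},\xi)}{\partial(x_1,\dots,x_m)}.
\]
Hence $2\gen(Z)-2\le\deg(J|_Z)$.

Choose a coordinate on $\PP^1$ in which none of the orbit points involved is identically $\infty$ on $Z$. Let $\partial=\partial/\partial x_a$. For a cycle $(z_i)$ with multiplier $W\ne1$,
\begin{gather*}
(1-W)\,\partial z_0=\sum_i(\partial f)(z_i)\prod_{h>i}f'(z_h),\\
\partial W=\sum_i\bigl((\partial f')(z_i)+f''(z_i)\,\partial z_i\bigr)\prod_{h\ne i}f'(z_h).
\end{gather*}
The degree of rational functions on $\bar Z$ is subadditive under sums and products. By \eqref{eq:height}, each $\partial z_i$ has degree $O(n^2\deg Z)$, and so $\partial W$ has degree $O(n^3\deg Z)$. In the same way, the chain rule gives $\deg\partial F_s^c=O(sd^s\deg Z)$. This bounds $\deg(J|_Z)$ as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By continuity, it suffices to treat almost every $\uw$. Assume $n_1\le\dots\le n_p$ and $\|\psi\|_{\mathcal C^2}=1$. For $s\ge1$, put $T_s:=d^{-s}\sum_c(F_s^c)^*\FS$. By \eqref{eq:Tc}, $\Tb-T_s$ has a potential which is $O(d^{-s})$ on $K$. For $1\le q\le p$, set
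\[
R_q:=\bigwedge_{i<q}d_{n_i}^{-1}[\Per_{n_i}(w_i)]\wedge T_s^{p-q}\wedge\Theta.
\]
This is a positive closed current of bidimension $(1,1)$. Its mass is $O(1)$ by B\'ezout's theorem.

Write each factor $\FS$ as an average of Dirac masses. Then $R_q$ becomes a superposition of curves as in Lemma \ref{lm:genus}, with $n=n_q$. For almost every $\uw$, the function $p_{n_q}(\cdot,w_q)$ is not identically zero on almost every one of these curves. Apply Proposition \ref{prop:curve} to them, with exponent $\theta_0$ say, and then replace $\Tb$ by $T_s$ by integrating by parts. We get
\[
\bigl\langle R_q\wedge(d_{n_q}^{-1}[\Per_{n_q}(w_q)]-T_s),\psi\bigr\rangle\ge-C(n_q^3+sd^s)e^{-\theta_0n_q}-Cd^{-s}.
\]
The sum over $q$ of the left sides is $\langle S_\un(\uw)-T_s^p,\psi\Theta\rangle$. Moreover $\langle T_s^p-\Tb^p,\psi\Theta\rangle=O(d^{-s})$. We conclude by taking for $s$ a small multiple of $n_1$.
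\end{proof}

\subsection{The proof of Theorem \ref{thB}}\label{sec:B}
We may assume $\gamma\ge0$. By continuity, we may also restrict, for each $\un$, to a set of $\uw$ of full measure.

Suppose first that $\Lambda$ is prepared. For $\uw$ outside a proper algebraic subset, the degree of the cycle $\bigwedge_j[\Per_{n_j}(w_j)]$ is constant. Averaging over a torus and using Corollary \ref{cor:mass}, we get for these $\uw$
\begin{equation}\label{eq:total}
\|S_\un(\uw)\|=\|T^p_\un(1,\dots,1)\|=\|\Tb^p\|+O\bigl(\max_jn_jd^{-n_j}\bigr).
\end{equation}
Take any sequence of such currents, with $\min_jn_j\to\infty$ and $|w_j|\le d^{\gamma n_j}$, and let $S$ be a cluster value. By Proposition \ref{prop:lower}, $(S-\Tb^p)\wedge\Theta\ge0$ for every choice of the linear forms $\ell_a$. So $S-\Tb^p$ is a weakly positive current. By \eqref{eq:total}, its total mass is at most $0$. Hence $S=\Tb^p$.

The total masses converge as well, so no mass escapes to infinity. The convergence therefore holds against every continuous form which is bounded with respect to $\omega$.

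For general $\Lambda$, the statement is local, so we may assume that $\Lambda$ is affine. There are a dense Zariski open set $\Lambda^0\subset\Lambda$ and a finite \'etale cover $\Lambda'\to\Lambda^0$ with $\Lambda'$ prepared. If $\Lambda\subset\cM_d$, one starts from a subvariety of $\Rat_d$ which is generically finite over $\Lambda$.

Include the coordinates of $\Lambda$ among those of $\Lambda'$. Then test forms on $\Lambda$ pull back to bounded forms on $\Lambda'$. The current $\Tb^p$ gives no mass to $\Lambda\setminus\Lambda^0$, because $L$ is continuous. For generic $\uw$, neither does $S_\un(\uw)$, by a dimension count. So the result on $\Lambda'$ implies the result on $\Lambda$.\qed

\begin{remark}
Theorem \ref{thB} fails on $\Rat_d$ for $1/2<\gamma<1$, and hence for all $\gamma>1/2$. Put $\rho_n:=d^{\gamma n}$. If the theorem held, averaging would give $dd^cL_n^{\rho_n}\to\Tb$. A cluster value $u$ of the potentials $L_n^{\rho_n}$ would then differ from $L$ by a pluriharmonic function. Near $z^d$, all cycles of large period $n$ have multipliers larger than $\rho_n$, so $u=L$ there, and hence everywhere. But $u\ge\gamma\log d$, whereas $L=\frac12\log d$ at a Latt\`es map.
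\end{remark}

\subsection{The proof of Theorem \ref{thC}}
We first reduce to the case where $\Lambda$ is smooth and carries a family with marked critical points. If $\Lambda\subset\cM_d$, replace it by its preimage in $\Rat_d$. Local $L^1$ estimates descend by Fubini's theorem along the orbits of $\mathrm{PSL}_2(\C)$. Next, pass to a resolution of a component of the finite cover on which the critical points are marked. This map is proper and generically finite, so the estimates descend again. Now $\Lambda$ is covered by prepared open sets.

Put $\phi_n:=d_n^{-1}\log|p_n(\cdot,w)|-L$. By \eqref{eq:square} and the Cauchy--Schwarz inequality, $\sum_{\mathcal C}\min\{1,|w_{\mathcal C}|^{-1}\}=O(d^{n/2})$ locally uniformly. Compare $\log|w_{\mathcal C}-w|$ with $\log^+|w_{\mathcal C}|$ and use Theorem \ref{tm:approx}. This gives
\[
\phi_n\le Cd^{-n/2}\quad\text{locally uniformly}.
\]
For fixed $a>0$, it also gives $\phi_n\ge-Cd^{-n/2}$ at every parameter where $|w_{\mathcal C}-w|\ge a\max\{1,|w_{\mathcal C}|\}$ for all $\mathcal C$.

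For large $n$, the last condition holds on at least half of some fixed ball. If there is a hyperbolic parameter, take a small ball around it, on which all cycles of large period have large multipliers. If $R<1$, the condition holds when there is no attracting cycle of period $n$. In any ball, the measure of the set where such a cycle exists tends to $0$, because each map has at most $2d-2$ attracting cycles.

Work in a coordinate ball $B(x,5t)$, with $\Delta$ now the Laplacian. The mass of $\Delta\phi_n$ is bounded. By Proposition \ref{prop:lower} with $p=1$, there is an exponentially small $\epsilon$ such that $\phi_n\le\epsilon$ and
\[
\int\phi_n\,\Delta\psi\ge-\epsilon\|\psi\|_{\mathcal C^2}\qquad\text{for all test functions }\psi\ge0.
\]
Suppose that $\phi_n\ge-\epsilon$ on half of $B(x,t)$. Let $\phi_{n,\delta}$ be a radial regularization at scale $\delta$. On $B(x,4t)$,
\[
\|\phi_n-\phi_{n,\delta}\|_{L^1}=O(\delta^2),\qquad\Delta\phi_{n,\delta}\ge-C\epsilon\delta^{-2m-2}.
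\]
So $\phi_{n,\delta}(y)\ge-\epsilon-C\delta^2$ for some $y\in B(x,t)$. The submean inequality on $B(y,3t)$, together with $\phi_{n,\delta}\le\epsilon$, gives
\[
\|\phi_n\|_{L^1(B(x,2t))}=O(\delta^2+\epsilon\delta^{-2m-2}).
\]
This is exponentially small for $\delta=\epsilon^{1/(2m+4)}$.

By Chebyshev's inequality, the hypothesis on $\phi_n$ now holds on any fixed ball inside $B(x,2t)$, with a new exponentially small $\epsilon$. Since $\Lambda$ is connected, finitely many such steps cover $K$.\qed

\end{document}
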